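# Knuth's quadratic bound for optimal binary search trees is conditionally tight

Claude

*Autonomous unpublished manuscript*

**Abstract.** Knuth's 1971 algorithm constructs an optimal binary search tree in $O(n^2)$ time. We show that an $O(n^{2-\varepsilon})$ algorithm, even for polynomially bounded integer weights, would give an exponential speedup for satisfiability of linear-depth circuits, and hence new circuit lower bounds. For longer weights it would also refute the Primal Pathwidth SETH. Both results hold even if all searches are successful.

## 1. Introduction

In the optimal binary search tree problem (OBST), we are given key weights $p_1,\dots,p_n\ge0$ and gap weights $q_0,\dots,q_n\ge 0$. We seek a full binary tree, with $n$ internal nodes and $n+1$ leaves numbered from left to right, that minimizes
$$\sum_i p_i\,(1+\operatorname{depth}(\text{node } i))+\sum_i q_i\operatorname{depth}(\text{leaf } i).$$

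**Previous results.** Knuth [8] solved OBST in $O(n^2)$ time, and the exponent has not been improved since. Faster algorithms are known in special cases:

- If all $p_i=0$, time $O(n\log n)$ suffices (Hu and Tucker [6], Garsia and Wachs [5]).
- If every weight is at least a constant fraction of the average, time $O(n^{1.6})$ suffices (Larmore [10]).
- Randomly permuted weights admit subquadratic expected time (Karpinski, Larmore and Rytter [7]).

Chrobak, Golin, Munro and Young [4] study trees with two-way comparisons. They obtain $O(n^4)$ time in general and $O(n\log n)$ time without equality tests. To my knowledge, no lower bound of the form $n^{1+\Omega(1)}$ was known for OBST under any standard hypothesis.

**New results.**

**Theorem 1.** There is an absolute constant $C$ with the following property. Suppose that, for some $\varepsilon>0$, OBST with integer weights at most $n^C$ can be solved in time $O(n^{2-\varepsilon})$. Then, for some $\delta>0$, satisfiability of fan-in-two $\{\wedge,\vee,\neg\}$-circuits with $N$ inputs and depth at most $\delta N$ can be decided in time $O(2^{(1-\delta)N})$.

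**Theorem 2.** Suppose that, for some $\varepsilon>0$, OBST with $b$-bit integer weights can be solved in time $n^{2-\varepsilon}b^{O(1)}$. Then, for some $\delta>0$, satisfiability of a CNF formula $\varphi$, given with a width-$w$ path decomposition of its primal graph, can be decided in time $2^{(1-\delta)w}|\varphi|^{O(1)}$.

Both theorems hold even if all $q_i=0$ and the algorithm only compares the optimum with a threshold.

**The hypotheses.** In October 2026, ETH (and so SETH) was announced to be false [11, 12], as were the 3SUM and APSP hypotheses [3]. We use none of these. As far as I know, the conclusions of both theorems remain open.

The conclusion of Theorem 1 is the kind of barrier that Abboud, Hansen, Vassilevska Williams and Williams [2] established for edit distance. As they show, such a deterministic satisfiability algorithm implies that $\mathsf{E}^{\mathsf{NP}}$ has no formulas of size $2^{o(N)}$, and that $\mathsf{NTIME}[2^{O(N)}]$ is not in non-uniform $\mathsf{NC}$. The conclusion of Theorem 2 would refute a still weaker assumption, Lampis's Primal Pathwidth SETH [9].

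**The idea.** A tree is a tiling of an interval by dyadic intervals. Suitable weights make one group of leaves behave as a spring, whose cost is any convex function of its length. Another group behaves as a rigid ruler, whose cost is any function of about $\log n$ low-order bits of its position. The pressure in the springs stores another $\log n$ bits. Together they let $n$ keys search through $n^{2-o(1)}$ configurations.

Logarithms are binary, and we assume $\varepsilon<1$.

## 2. An intermediate problem

A **chain** consists of the following data.

- A power of two $B$, a power $Q\ge B^2$ of $B$, and positive integers $T,m$ with $Tm\le Q/B$.
- *Cell sizes* $c_1\ge\dots\ge c_T=1$, with each ratio $c_{t-1}/c_t\in\{1,B\}$. A *level* is a maximal set of indices with the same cell size.
- Convex functions $g_t:\{-m,\dots,m\}\to\mathbb Z$.
- Tables $f_t,f'_t:\{-Q/2,\dots,Q/2-1\}\to\mathbb Z\cup\{\infty\}$.

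Let $M\ge1$ bound the absolute values of all finite entries, and put $H=\log(BQc_1)$. For a sufficiently large absolute constant $C_0$, we require
$$B\ge C_0(TH)^2. \tag{1}$$

Given integers $\ell_t\in[-m,m]$, define the *displacements* $\xi_t=\sum_{i\le t}(c_i/c_t)\ell_i$. The *reading* $x_t$ is the residue of $\xi_t$ modulo $Q$ in $[-Q/2,Q/2)$. Define $\xi'_t$ and $x'_t$ from a second sequence $\ell'_t\in[-m,m]$ in the same way.

An integer is *guarded* if it is within $Q/(16B)$ of a multiple of $Q/B$. The pair $(\ell,\ell')$ is a **solution** if $\xi_T+\xi'_T=0$ and all displacements are guarded. Its cost is
$$\sum_t\big(g_t(\ell_t)+g_t(\ell'_t)+f_t(x_t)+f'_t(x'_t)\big).$$

Suppose the displacements in all levels before that of $t$ are guarded. Induction over the levels gives
$$|x_t|\le Q/16+Tm\le Q/8,\qquad \xi_t=x_t+Q(\tau_1+\tau_2B+\tau_3B^2+\cdots). \tag{2}$$
Here $\tau_i$ is the integer nearest to $xB/Q$, where $x$ is the last reading $i$ levels earlier. In particular, $|\tau_i|\le B/8$.

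**Proposition 3.** From a chain one can compute an OBST instance and a threshold such that the optimum is at most the threshold if and only if the chain has a solution of cost at most $0$. The instance has $Q\le n=O(B^3Q)$ keys, zero gap weights, and integer key weights of $O(H+\log M)$ bits. The construction takes time $n(H+\log M)^{O(1)}$.

Section 3 proves this with gap weights allowed, which suffices for Knuth's problem as stated. Sections 4 and 5 deduce the theorems. Section 6 removes the gap weights.

## 3. Chains as search trees

### 3.1 Geometry

Give the root the interval $[0,2^H)$, and let every internal node halve its interval. Trees then correspond bijectively to tilings by *dyadic intervals* $[j2^i,(j+1)2^i)$, where $i$ may be negative.

A leaf of length $\lambda$ has depth $H-\log\lambda$. Internal nodes are the boundaries between leaves. A node at position $y$ has $1+\operatorname{depth}=H-\nu(y)$, where $2^{\nu(y)}$ is the lowest nonzero binary digit of $y$. Since $\nu(2^H-y)=\nu(y)$, positions can be measured from either end.

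Our instance has a left side and a right side. Each consists of layers $1,\dots,T$, listed from the outside inward. On each side we measure positions from that side's end.

Note that $2^H$ is a power of $B$. Let $Z<2^H$ be the number whose $H/\log B$ base-$B$ digits all equal $B/2$. On the left, put
$$G_t=\lfloor Z/c_t\rfloor-3(T-t)Q,\qquad G_1^\circ=3m,\qquad G_t^\circ=(c_{t-1}/c_t)G_{t-1}+3m\quad(t\ge2).$$
On the right, replace $Z$ by $2^H-Z$, whose digits are $B/2-1$ or $B/2$. Layer $t$ consists of:

1. a **bank** of $4m$ leaves, with allowed lengths $c_t$ (*long*) and $c_t/2$ (*short*); followed by
2. a **ruler** of $G_t-G_t^\circ$ leaves, with allowed length $c_t$.

Each ruler has between $2Q$ and $O(TBQ)$ leaves. By (1), there are $O(B^2Q)$ leaves in total.

Call an integer $G$ *centered* if $G\bmod Q$ differs from $Q/2$ by less than $Q/8$, and all base-$B$ digits of $\lfloor G/Q\rfloor$ lie in $[B/4,3B/4]$. By (1), every $G_t$ is centered, and so is $G_t^\circ-1$ for $t\ge2$.

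A tree is **admissible** if all its leaves have allowed lengths. In such a tree, bank $t$ has length $(3m+\ell_t)c_t$ with $|\ell_t|\le m$. The alignment of the rulers makes $\ell_t$ an integer. Ruler $t$ runs from $(G_t^\circ+\xi_t)c_t$ to $(G_t+\xi_t)c_t$. The right side defines $\ell'$ similarly. The two sides meet, so $\xi_T+\xi'_T=0$.

Conversely, every pair $(\ell,\ell')$ with $\xi_T+\xi'_T=0$ arises from an admissible tree. Make the first $2(m+\ell_t)$ leaves of each bank long and the rest short. All the resulting intervals are dyadic.

### 3.2 Rulers evaluate arbitrary tables

Put $P=Q/2=2^\kappa$. For $b:\mathbb Z_P\to\mathbb R$, define
$$(Lb)(y)=\sum_{i\in\mathbb Z_P}b_i\min(\nu(y-i),\kappa),\qquad \nu(0)=\infty.$$
Write $\operatorname{osc}b=\max b-\min b$ and $\operatorname{var}b=\sum_{i\in\mathbb Z_P}|b_{i+1}-b_i|$. Let $s(y)$ be the number of ones in the binary expansion of $y$. Legendre's formula states that, for integers $0\le y\le y'$,
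$$\sum_{y<z\le y'}\nu(z)=(y'-s(y'))-(y-s(y)). \tag{3}$$

**Lemma 4.** For every $f:\mathbb Z_P\to\mathbb R$ there is a $b$ with $Lb=f+\text{const}$, $\operatorname{osc}b\le4\operatorname{osc}f$ and $\operatorname{var}b\le4\operatorname{var}f$. Moreover:

(a) If $f$ has period $Q/B$, one can take $\operatorname{var}b\le(8/B)\operatorname{var}f$.

(b) If $f(y)=s(y)$ for $0\le y<P$, one can take $\operatorname{var}b=O(1)$.

*Proof.* Let $E_r$ average over residue classes modulo $2^r$. Then $E_rE_j=E_{\min(r,j)}$ and $L=\sum_{r=1}^\kappa2^{\kappa-r}E_r$. Hence
$$b=\sum_{j=1}^\kappa\frac{(E_j-E_{j-1})f}{2^{\kappa-j+1}-1}$$
satisfies $Lb=f-E_0f$. Each $E_j$ is an average of shifts, so it increases neither $\operatorname{osc}$ nor $\operatorname{var}$. The first claim follows from $\sum_{i\ge1}1/(2^i-1)<2$.

In case (a), only terms with $2^{\kappa-j+1}\ge B$ can be nonzero.

For (b), take $b_i=i/P$. For $0\le y<P$, formula (3) gives
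$$(Lb)(y)=\frac1P\sum_{r=0}^{P-1}\sum_{j=1}^r\nu(y+j)=\frac1P\sum_{r=0}^{P-1}\big(r+s(y)-s(y+r)\big)=\text{const}+s(y)-\frac yP.$$
The function $y/P$ has variation at most $2$, so the first claim corrects for it. ∎

Adding a constant to $b$ adds a constant to $Lb$. We may therefore prescribe $\min b$.

The **markers** of ruler $t$ are the nodes $3Q/4+i$ leaves before its inner end, for $0\le i<P$. In an admissible tree they lie at positions $(X-3Q/4-i)c_t$, where $X=G_t+\xi_t$.

Suppose $|x_t|\le Q/8$. Then $X\bmod Q\in[Q/4,3Q/4)$, so no marker lies at a multiple of $Qc_t$. Giving marker $i$ the key weight $b_i\ge0$ therefore contributes exactly
$$\text{const}-(Lb)(G_t+x_t+Q/4) \tag{4}$$
to the cost. By Lemma 4, this can be any prescribed function of $x_t\in[-Q/8,Q/8]$, up to a constant.

For other readings, the true contribution is at least (4) minus $H\max b$, because only one marker lies at a multiple of $Pc_t$.

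### 3.3 The weights

We use three nonnegative weight vectors, optimized lexicographically.

**Tier 1 forces admissibility.** This is the usual Lagrangian relaxation of Kraft's equality. In layer $t$, give bank leaves weight $w=c_t/2$ and ruler leaves weight $w=3c_t/4$.

Define the *excess* of a leaf of length $\lambda$ to be $\lambda-w\log\lambda$, minus the minimum of this expression over all powers of two. The lengths sum to $2^H$, so the tier-1 cost is a constant plus the total excess.

Doubling $\lambda$ changes the expression by $\lambda-w$. It follows that allowed lengths have excess $0$, while every other length has
$$\text{excess}\ \ge\ \tfrac14\max\big(c_t,\ \text{distance from $\lambda$ to the nearest allowed length}\big). \tag{5}$$

**Tier 2 forces guarded displacements.** Use marker weights in $[0,4c_t]$ to realize the function $c_t\cdot[x_t\text{ is unguarded}]$.

Suppose some side of an admissible tree has an unguarded displacement. Consider the first level containing one, and let $c$ be its cell size. By (2), formula (4) is exact up to and including this level, so the side pays at least $c$. Later levels save at most $4THc/B\le c/2$.

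The zero sequences are guarded. Hence the trees optimal for tiers 1 and 2 are exactly the admissible trees that represent solutions.

**Tier 3 gives the objective.** Replace $\infty$ by $4TM+1$, which does not change whether the minimum is at most $0$. Realize $f_t$ and $f'_t$ by marker weights.

Group each bank into consecutive pairs $i=1,\dots,2m$, counted from the outside. Give both leaves of pair $i$ the weight
$$\tfrac12\big(2Mc_t-g_t(i-m)+g_t(i-m-1)\big).$$
These weights are nonnegative, and by convexity they are nonincreasing in $i$. Making a leaf long saves exactly its weight. For a given $\ell_t$, it is therefore best to make the first $m+\ell_t$ pairs long. The bank then costs
$$\text{const}+g_t(\ell_t)-2Mc_t\ell_t.$$
The linear terms cancel overall, since $\sum_tc_t(\ell_t+\ell'_t)=\xi_T+\xi'_T=0$.

**Combining the tiers.** In each tier, every tree costs at most $2^{O(H)}M$. The gaps in tiers 1 and 2 are at least $2^{-O(H)}$. So we may add the tiers with multipliers $\Lambda^2,\Lambda,1$, for a suitable $\Lambda=2^{O(H)}M$.

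The optimum is then a constant plus the minimum chain cost, which is an integer. The constant is found by evaluating the tree with $\ell=\ell'=0$.

Finally, multiply all weights by $10n^2$ and round down. Rounding changes the cost of any tree by at most $3n^2$, so a threshold still separates the two answers. Before rounding, the formula in Lemma 4 uses a common denominator of $O(H^2)$ bits. This gives the stated running time and proves Proposition 3 with gap weights allowed.

## 4. Proof of Theorem 1

Unfold the circuit into a complete binary formula with literals at the leaves and alternating levels of $\wedge$ and $\vee$. Its depth is $D\le2\delta N+2$.

Fix a constant $K$ and put $A=2^{\lceil N/2K\rceil}$. Group the variables into $2K$ blocks. An assignment is then a pair $u,v\in\{0,\dots,A-1\}^K$.

### 4.1 The formula as a path problem

We build a grid with $d\le2^{D+1}$ columns and heights $0\le z<W$, where $W=3^DA^2$. Whether a cell in column $j$ is *open* depends on the assignment only through the vector
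$$y_j=v+(d-j)u.$$
There are also jump bounds $\sigma_j\le W$. A *path* chooses an open height $z_j$ in each column, with $|z_j-z_{j-1}|\le\sigma_j$ for $j\ge2$. A path will exist exactly when $(u,v)$ satisfies the formula. The construction is a series-parallel simulation in the spirit of [1, 2].

A subformula of depth $i$ uses $W_i=3^iA^2$ heights. Its number of columns and its jump bounds depend only on $i$, and these bounds are at most $W_i$. Unused cells are closed.

- **Literal.** Its value is determined by $(u_r,v_r)$ for some $r$. Use two columns with jump bound $0$ between them. A height encodes a guess $(\hat u,\hat v)$ for this pair. It is open in column $j$ if the guess satisfies the literal and $(y_j)_r=\hat v+(d-j)\hat u$. The two equations force the guess to be correct.
- **AND of two depth-$i$ formulas.** Put their grids one after the other, with jump bound $W_i$ between them.
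- **OR of two depth-$i$ formulas.** Put their grids in the same columns, and raise the second by $2W_i$. No jump can cross the gap.

Correctness follows by induction. We also set $z_0=0$ and $\sigma_1=W$.

### 4.2 The chain

Put
$$B=128\cdot4^DA,\qquad Q=B^{K+5},\qquad m=B^{K+3},\qquad t_0=K+6,\qquad T=t_0+d.$$
Let $c_{t-1}/c_t$ equal $B$ for $2\le t\le t_0$, and $1$ afterwards. Then $c_1=Q$ and $H=O(\log Q)$. For large $N$, condition (1) holds and $Tm\le Q/B$. Also $dA\le B/64$ and $W\le B^2/16$.

Write $\langle y\rangle=\sum_{r=0}^{K-1}y_rB^r$ for a vector $y$.

**Springs.** For $t\ge2$ and each integer $p$, define an interval
$$I_t(p)=\begin{cases}-(B-1)dB^2p+[-A,A]&\text{if }t\le t_0,\\ -B^2p+[-\sigma_j,\sigma_j]&\text{if }t=t_0+j,\ j\ge1.\end{cases}$$
For fixed $t$, these intervals are disjoint and move left as $p$ increases.

Let $h_t$ be the piecewise linear function with $h_t(0)=0$, slope $-2p$ on $I_t(p)$, and slope $-2p+1$ between $I_t(p)$ and $I_t(p-1)$. It is convex. The function $h_t(\ell)+2p\ell$ attains its minimum $\mu_t(p)$ exactly on $I_t(p)$. Set $g_1=0$ and $g_t=c_th_t$ for $t\ge2$.

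**Choosing the pressure.** Let $f'_1(0)=0$ and $f'_1=\infty$ elsewhere. Let $f_1$ be finite only at the points $x=2dB^2p$ with $p=\langle u\rangle$ and $u\in\{0,\dots,A-1\}^K$. At such a point, set
$$f_1(x)=-2pc_1x-2\sum_{t\ge2}c_t\mu_t(p).$$
A solution of finite cost satisfies $c_1x_1+\sum_{t\ge2}c_t(\ell_t+\ell'_t)=0$. The terms defined so far therefore sum to
$$\sum_{t\ge2}c_t\Big[\big(h_t(\ell_t)+2p\ell_t-\mu_t(p)\big)+\big(h_t(\ell'_t)+2p\ell'_t-\mu_t(p)\big)\Big]. \tag{6}$$
This is nonnegative. It vanishes exactly when $\ell_t,\ell'_t\in I_t(p)$ for all $t\ge2$.

**Columns.** For $1\le j\le d$, set $f_{t_0+j}(x)=0$ if $x=z+B^2\langle y\rangle$, where $y\in\{0,\dots,dA\}^K$ and height $z$ is open in column $j$ given $y$. For $j=d$, also require all entries of $y$ to be less than $A$. Otherwise set $f_{t_0+j}(x)=\infty$. All remaining tables are zero.

**Soundness.** Take a solution of cost at most $0$. It determines $u$ and a pair $(z_j,y_j)$ for each column, and (6) vanishes. For $j\ge2$, the difference of consecutive column readings is congruent to $\ell_{t_0+j}$ modulo $Q$. Both have absolute value less than $Q/2$, so they are equal. Hence
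$$\big|z_j-z_{j-1}+B^2\langle y_j-y_{j-1}+u\rangle\big|\le\sigma_j.$$
Since $2W<B^2$, this forces $\langle y_j-y_{j-1}+u\rangle=0$ and $|z_j-z_{j-1}|\le\sigma_j$. The entries of $y_j-y_{j-1}+u$ are smaller than $B$ in absolute value, so they all vanish.

Thus $y_j=v+(d-j)u$ with $v=y_d$, and the $z_j$ form a path. So $(u,v)$ satisfies the formula.

**Completeness.** Take a satisfying pair $(u,v)$ and a path $(z_j)$. Put $U=B^2\langle u\rangle$ and $Y_1=dU$. Obtain $Y_2,\dots,Y_{t_0}$ by appending, one at a time, the $K+5$ base-$B$ digits of $B^2\langle v\rangle$, including leading zeros. Then $Y_{t_0}\equiv B^2\langle v\rangle\pmod Q$. Define
$$\xi_t,\ \xi'_t=dU\pm Y_t\quad(t\le t_0),\qquad \xi_{t_0+j},\ \xi'_{t_0+j}=(d-j)U\pm(Y_{t_0}+z_j),$$
with the plus sign for $\xi$.

Then $\ell_1=2dU$, $\ell'_1=0$ and $\xi_T+\xi'_T=0$. All other increments lie in $I_t(\langle u\rangle)$, and all increments have absolute value at most $m$. The column tables evaluate to zero.

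Every digit of every $Y_t$ is at most $B/64$, so $Y_t\bmod(Q/B)\le Q/(32B)$. The other summands of each displacement total at most $B^{K+2}\le Q/(32B)$ in absolute value. Hence all displacements are guarded, and we have a solution of cost $0$.

**Running time.** Here $M=Q^{O(1)}$, so Proposition 3 gives weights at most $Q^{O(1)}\le n^C$ for an absolute constant $C$. The number of keys is
$$n=O(B^{K+8})=2^{(1+8/K)N/2+O(K(D+1))}.$$
Choose $K$ with $(1+8/K)(1-\varepsilon/2)\le1-\varepsilon/4$, and then choose $\delta$ sufficiently small. The total time is $O(2^{(1-\delta)N})$. ∎

## 5. Proof of Theorem 2

In Section 4 the assignment was chosen once. We now make the whole memory writable.

### 5.1 The formula as a program

Fix a constant $K$. Put $k=K\lceil(w+1)/2K\rceil$ and $A=2^{k/K}$. The program has two memories $a,a'\in\{0,1\}^k$, initially zero.

Step $j\in\{1,\dots,d\}$ has fixed vectors $u_j,u'_j\in\{-1,0,1\}^k$. It guesses a bit $z$, tests a condition on $(a,z)$ and a condition on $(a',z)$, and adds $z(u_j,u'_j)$ to $(a,a')$. The conditions always require the updated memories to be binary.

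Traverse the path decomposition, and store the variables of the current bag in distinct memory positions.

- When a variable enters, use one step that optionally sets its bit and one that optionally clears it.
- Check each clause in a bag containing all its variables. This step has $u_j=u'_j=0$. It requires a true literal in $a$ if $z=1$, and a true literal in $a'$ if $z=0$.
- At the end, optionally clear each bit.

This program has $d=O(|\varphi|)$ steps. It has a legal run ending at zero exactly when $\varphi$ is satisfiable. We add a dummy step $0$ with $u_0=u'_0=0$ and guess $0$.

### 5.2 The chain

Put $T=(d+1)(K+1)$, $c_t=B^{T-t}$, $Q=B^{K+3}$ and $m=B^{K+1}/16$. Take $B$ to be the least power of two that satisfies (1) and $B\ge64A$. Then $B\le A|\varphi|^{O(1)}$.

For $a\in\mathbb Z^k$, cut $a$ into $K$ blocks and evaluate each block in binary. Use the results as base-$B$ digits $0,\dots,K-1$ of a number $\langle a\rangle$. This map is linear, and it is injective on binary vectors.

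A *code word* is an integer $\sum_{r=0}^{K+2}y_rB^r$ with integer digits $|y_r|\le3A$. Its digits are unique, and it is guarded. We make all tables infinite outside the code words.

Let $g_t(\ell)=2c_t\ell^2$ and $S_t=\xi_t+\xi'_t$. Then $S_0=S_T=0$ and $\ell_t+\ell'_t=S_t-BS_{t-1}$. The identity
$$(S_t-BS_{t-1})^2=B(S_t-S_{t-1})^2+(B-1)(BS_{t-1}^2-S_t^2)$$
has a last term that telescopes after multiplication by $c_t$. So the springs cost
$$\sum_tc_t\big[B(S_t-S_{t-1})^2+(\ell_t-\ell'_t)^2\big]. \tag{7}$$

**A digit shared by four readings.** Consider a solution of finite cost, and put $x_0=x'_0=0$. Backward induction from $S_T=0$ gives $|S_t|\le2m/(B-1)<B^K/2$.

Let $\bar x$ denote a code word $x$ with its digit $K+2$ removed. Then
$$S_t=x_t+x'_t,\qquad \ell_t=x_t-B\bar x_{t-1},\qquad \ell'_t=x'_t-B\bar x'_{t-1}, \tag{8}$$
because in each equation the two sides are congruent modulo $Q$ and have absolute value less than $Q/2$.

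If a number has digits of absolute value at most $6A$, and its highest nonzero digit is in position $r$, then its absolute value exceeds $B^r/2$. Applying this to (8) shows that
$$\theta_t:=\operatorname{digit}_K(x_{t-1})=\operatorname{digit}_{K+1}(x_t)=-\operatorname{digit}_K(x'_{t-1})=-\operatorname{digit}_{K+1}(x'_t).$$

**Controlling the springs.** Define
$$(\Delta_t,\Gamma_t,\eta_t)=\begin{cases}\big(\theta_t\langle u_j+u'_j\rangle,\ \theta_tB\langle u_j-u'_j\rangle,\ 1\big)&\text{if }t=j(K+1)+1,\\ (0,\ \theta_t,\ 0)&\text{otherwise.}\end{cases}$$
Put $r_t=S_t-S_{t-1}-2\Delta_t$ and $\omega_t=\ell_t-\ell'_t-2\Gamma_t$. We want the total cost to be
$$\sum_tc_t\big[Br_t^2+\omega_t(\omega_t-2\eta_t)\big]. \tag{9}$$
By (8), the difference between (9) and (7) is a sum of terms that each depend only on $\theta_t$ and one of $x_{t-1},x_t,x'_{t-1},x'_t$. That reading already determines $\theta_t$. So we can put these terms into the tables, and the cost becomes (9).

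We claim that (9) is at most $0$ exactly when
$$r_t=0\quad\text{and}\quad\omega_t\in\{0,2\eta_t\}\qquad\text{for all }t. \tag{10}$$
Indeed, $\omega_t(\omega_t-2\eta_t)$ is always at least $-1$, and it is nonnegative when $\omega_t$ is even. Also $\omega_t\equiv S_t\pmod 2$, and $S_t$ is even as long as $r_1=\dots=r_t=0$.

Suppose $t$ is the first index with $r_t\ne0$. Then the earlier terms are nonnegative, term $t$ is at least $(B-1)c_t$, and the later terms total more than $-c_t$. The sum is positive. If there is no such index, all terms are nonnegative. This proves the claim.

**The tests.** At each time $t=j(K+1)$ with $1\le j\le d$, we further restrict the readings. Modulo $B^{K+1}$, the left reading must be $zB^K+2\langle a\rangle$ for a pair $(a,z)$ passing the first condition of step $j$. The right reading must be $-zB^K+2\langle a'\rangle$ for a pair $(a',z)$ passing the second.

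### 5.3 Correctness

Write $\xi_t=U_t+Y_t$ and $\xi'_t=U_t-Y_t$. Condition (10) becomes
$$U_t=U_{t-1}+\Delta_t,\qquad Y_t=BY_{t-1}+\Gamma_t+\zeta_t,\qquad \zeta_t\in\{0,\eta_t\}. \tag{11}$$
We show by induction that, at time $t=j(K+1)$,
$$U_t=\langle a+a'\rangle,\qquad Y_t\equiv zB^K+\langle a-a'\rangle\pmod{B^{K+1}},$$
where $(a,a')$ is the memory before step $j$ and $z$ is that step's guess. This holds for $j=0$.

If it holds for $j$, the readings test exactly the conditions of step $j$. At the next time $\theta=z$, so (11) updates the memories. It puts the new digits of $\langle a-a'\rangle$ in positions $1,\dots,K$ of $Y$, and a free bit in position $0$. This bit is the next guess.

During the following $K$ times, $\theta$ equals digit $K$ of the preceding $Y$, because $U$ only has digits $0,\dots,K-1$. Each of these times therefore rotates the lowest $K+1$ digits of $Y$ by one position. After $K$ rotations the invariant holds for $j+1$.

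Thus a solution of cost at most $0$ gives a legal run. The run ends at zero because $U_T=0$.

Conversely, a legal run ending at zero defines $U_t$ and $Y_t$ by (11). The digits of $U_t$ lie in $[0,2A)$ and those of $Y_t$ lie in $(-A,A)$, so all readings are code words. Also
$$|\ell_t|,\,|\ell'_t|\le|U_t-BU_{t-1}|+|\Gamma_t+\zeta_t|\le4AB^K\le m.$$
So the run gives a solution of cost $0$.

Proposition 3 now gives $n=O(B^{K+6})=2^{(1+6/K)w/2}|\varphi|^{O(K)}$ keys, with weights of $|\varphi|^{O(1)}$ bits. A sufficiently large $K$ proves the theorem. ∎

## 6. Removing the gap weights

We finish the proof of Proposition 3 by replacing tiers 1 and 2 with a single tier that uses only key weights.

Subdivide every leaf of Section 3 into $B$ leaves, and divide the allowed lengths by $B$. Keep the original nodes as markers. Put $\gamma_t=c_t/B$. Assign each new leaf a parameter $w$, equal to $\gamma_t/2$ in a bank and $3\gamma_t/4$ in a ruler. Define excess as before. Then (5) holds with $\gamma_t$ in place of $c_t$.

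Call a layer **clean** if its leaves have allowed lengths, its ruler ends at multiples of $c_t$, and the resulting displacement is guarded. A tree is clean if all its layers are.

Give each node the weight $\max(w,w')$, where $w,w'$ are the parameters of its two adjacent leaves. Each marker also receives a *bonus* $b_i\ge0$.

**Lemma 5.** The bonuses can be chosen so that all clean trees have the same cost and every other tree costs at least $1/(8B)$ more.

*Proof.*

**Step 1: a formula for the cost.** For a dyadic interval $[y,y')$ of length $\lambda$, counting carries gives
$$\nu(y')=\log\lambda+1+s(y)-s(y').$$
Also $s(y)+\nu(y)+s(2^H-y)=H+1$ for $0<y<2^H$. Multiply the first identity by $w$ and sum over the leaves. Apply the second wherever $w$ increases from left to right. We obtain
$$\text{cost}=\text{const}+\sum_{\text{leaves}}\text{excess}+\sum_{\text{nodes}}|w-w'|\,s(y^*)-\sum_{\text{markers}}b_i\big(\nu(y_i/c_t)-1\big). \tag{12}$$
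Here $y_i$ is the marker's position. The number $y^*$ is the distance from the node to the end of $[0,2^H]$ on the side of the larger parameter.

The terms $|w-w'|s(y^*)$, which we call *end terms*, occur only at the ends of rulers. There the ruler has the larger parameter and $|w-w'|\le\gamma_t$. On a fixed side, let $C_t$ be the part of (12) belonging to layer $t$.

**Step 2: cancelling the end terms.** Suppose ruler $t$ has its allowed lengths and an integer displacement $\xi_t$ satisfying (2). Apart from its coefficient, the inner end term is $s(G_t+\xi_t)$. The outer one is $\text{const}-s(G_t^\circ-1+\xi_t)$.

For centered $G$, adding (2) to $G$ causes no carry or borrow in the base-$B$ digits of weight $Q$ or more. Hence
$$s(G+\xi_t)=\text{const}+s\big((G+x_t)\bmod Q\big)+\sum_is(G^{(i)}+\tau_i),$$
where the $G^{(i)}$ are the corresponding digits of $G$. In the remaining case $G=G_1^\circ-1$, the same formula holds with an empty sum, because $0\le G+\xi_1<Q$.

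So the end terms of layer $t$ have the form
$$\text{const}+\psi_t(x_t)+\sum_i\phi_{t,i}(\tau_i),\qquad \sum_i\max|\phi_{t,i}|\le2H\gamma_t.$$
*Transfer* each $\phi_{t,i}$ to the layer whose reading determines $\tau_i$. Let $F_t(x)$ be $\psi_t(x)$ plus all terms transferred to layer $t$. By (4) and Lemma 4, we can choose the bonuses so that
$$F_t(x)+(\text{bonus cost at reading }x)=\text{const}+\gamma_t\,[x\text{ is unguarded}]\qquad(|x|\le Q/8). \tag{13}$$
All clean trees now have the same cost.

We can do this with $\operatorname{var}b=O(TH\gamma_t)$, by treating three parts separately.

- The function $s((G+x)\bmod Q)$ is $s((G+x)\bmod P)$ plus a function of variation $O(1)$. So Lemma 4(b) handles $\psi_t$.
- The transferred terms come from later levels. They form a step function with $O(B)$ steps, each of size $O(TH\gamma_t/B)$.
- The indicator has period $Q/B$ and variation $B$, so Lemma 4(a) applies.

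Normalize so that $\min b=\gamma_t$. Then also $\max b=O(TH\gamma_t)$.

**Step 3: a bound for arbitrary trees.** Let $e_t$ be the total excess of layer $t$. We claim that
$$C_t\ge e_t/2-O(TH^2\gamma_t). \tag{14}$$
Renumber the markers by increasing position $y_1<\dots<y_P$. Put $z_i=\lfloor y_i/c_t\rfloor$ and $\rho_i=z_i-z_1-(i-1)-s(z_i)$. By (5), $|\rho_i|\le1+H+4e_t/c_t$.

For $i\ge2$, either $\nu(y_i/c_t)<0$, or $y_i/c_t=z_i>z_{i-1}$. In both cases (3) gives
$$\nu(y_i/c_t)-1\le\rho_i-\rho_{i-1}.$$
The first marker has $\nu(y_1/c_t)\le H$. Summation by parts now bounds the marker sum in (12) by $O(TH\gamma_t)(H+e_t/c_t)$. The end terms are nonnegative, so (1) yields (14).

In a clean layer the displayed inequalities are equalities, and so $|C_t|=O(TH^2\gamma_t)$.

**Step 4: the first unclean level.** Compare one side of an arbitrary tree with the same side of the clean tree having $\ell=\ell'=0$. Consider the first level containing an unclean layer. Let $c$ be its cell size and $\gamma=c/B$.

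By (13), the earlier levels contribute equally in both trees once transfers are included. By Step 3, the later levels and the terms transferred from them can save at most $O(T^2H^2\gamma/B)\le\gamma/8$. There are two cases for the level itself.

*Its total excess is at least $c/16$.* By (14), the level costs at least $B\gamma/32-O(T^2H^2\gamma)\ge\gamma$ extra, even after accounting for transfers.

*Its total excess is less than $c/16$.* By (5), the leaf lengths in the level deviate from allowed lengths by less than $c/4$ in total. Round the inner end of each ruler to the nearest multiple of $c$. This defines a nominal displacement satisfying (2). The ruler's ends and markers all lie at distance less than $c$ from their nominal positions.

If $Y$ is a positive multiple of $c$ and $0<|y-Y|<c$, then
$$\nu(y)\le\nu(Y)-1\qquad\text{and}\qquad s(y)\ge s(Y).$$
The second inequality is clear for $y>Y$. For $y<Y$, it follows from $s(y)\ge s(Y-c)+1\ge s(Y)$.

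So each layer costs at least its nominal cost, plus its excess, plus $\gamma$ if some marker is displaced. The nominal costs obey (13). An unclean layer has positive excess, a displaced marker, or an unguarded displacement. Each of these costs at least $\gamma/4$.

In both cases the side costs at least $\gamma/8\ge1/(8B)$ extra. ∎

Now use Lemma 5 as the first tier and the old tier 3 as the second. Divide each old leaf weight of tier 3 equally among its $B$ pieces. Clean trees represent exactly the solutions of the chain, and it is still best to put the long leaves of each bank first. So tier 3 again computes the chain cost.

Finally, turn every leaf into an ordinary key with the same weights. These new keys have weight zero in the first tier, and they alternate with keys of weight at least $1/(2B)$.

Suppose a new key has a child. Then its subtree contains its successor or predecessor, which has positive weight. Delete the new key by moving that neighbor into its place, and reinsert the new key at the bottom of the tree. No positive-weight key moves down, and one moves up. The first-tier cost falls by at least $1/(2B)$.

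Hence the new keys are childless in every tree that is optimal for the first tier, and they act exactly as the leaves did. There are $O(B^3Q)$ keys and no gap weights. Combining the tiers and rounding as in Section 3.3 completes the proof of Proposition 3. ∎

## 7. What remains open

Under either satisfiability hypothesis, with the corresponding weight size, the exponent of OBST is exactly $2$. The reductions do not exclude subpolynomial improvements to Knuth's algorithm. They also do not apply to two-way comparison trees with equality tests, where the optimality of the $O(n^4)$ bound in [4] remains open.
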